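\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\begin{document}

\title{Completeness of superintegrability in Euclidean spaces of dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find all real algebraic potentials on Euclidean $n$-space, $n\ge3$, that are classically maximally superintegrable. The constants of the motion may have any order, and separation of variables is not assumed. Every such potential is an orthogonal sum of blocks from an explicit list of five families, possibly with one Coulomb term added. The proof uses the complex singularities of the potential.
\end{abstract}

\section{Introduction}

A Hamiltonian
$$H=\tfrac12\,p\cdot p+V(x)$$
on Euclidean space $E_n$ is maximally superintegrable if it has $2n-1$ functionally independent constants of the motion. For quadratic constants, Kalnins, Kress, Pogosyan and Miller \cite{KKPM} found all such systems on the complex plane and 2-sphere. In three dimensions there are Evans' list \cite{EVA} and the classification of non-degenerate potentials \cite{KKM}. The general theories in higher dimension \cite{KSV,GGK} also concern quadratic constants.

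For constants of higher order, the systematic work has mostly been done in the plane, with Cartesian or polar separation assumed \cite{MPW,MSW,EWY,GG}. There are also necessary conditions for homogeneous potentials \cite{MPY}. Separability cannot be expected in general, as the Calogero--Moser systems \cite{WOJ,CFS} and a potential of Post and Winternitz \cite{PW} show. Hakobyan, Lechtenfeld and Nersessian \cite{HLN} suggested that Calogero--Moser terms give the only superintegrable deformations of the oscillator and Coulomb problems.

Here we classify the superintegrable potentials for every $n\ge3$, with no restriction on order or separability. We assume that $V$ is a real analytic, algebraic function on some domain. We call $V$ {\it superintegrable} if $H$ has $2n-1$ independent algebraic constants of the motion or, equivalently, if its complex trajectories are algebraic curves. This covers constants that are polynomials of any degree in the momenta with algebraic coefficients. Transcendental potentials are not treated.

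Section 2 gives the list. Sections 3 and 4 split $V$ into a rational function, a Coulomb term, and terms attached to pencils of hyperplanes. Sections 5 and 6 treat the two kinds of pencil in turn, and Section 7 shows that the list is complete. Five elementary facts, cited as A1--A5, are proved in the Appendix. We write $\N=\{0,1,2,\dots\}$.

\section{Superintegrability in $E_n$}

In the following {\it blocks} all sums are finite and the $k_j$ are nonzero rational numbers. The other constants may be complex, as long as $V$ is real on some domain.

\begin{itemize}
\item[{\bf [E1]}] On a line, $V(x)$ is defined by
$\displaystyle \omega x=\sum_j k_j\sqrt{2(V-e_j)}$, with $\omega\neq0$.

\item[{\bf [E2]}] On a line, $V$ is constant, or is defined by
$\displaystyle x=P(V)+\sum_{j}\sum_{k\ge0}c_{jk}(V-e_j)^{-1/2-k}$, with $P$ a polynomial.

Potentials of these two kinds occur in \cite{MSW,GKNN,GT}.

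\item[{\bf [E3]}] On a plane with polar coordinates $r,\varphi$,
$$V=\tfrac12\omega^2r^2+\frac1{r^2G(\varphi)},\qquad
\varphi=\varphi_0+\sum_jk_j\arccos\sqrt{G/e_j}.$$
Two terms with $k_1=k_2$ give the potentials of \cite{TTW}. Compare \cite{EWY,GG}.

\item[{\bf [E4]}] $\displaystyle V=\tfrac12\omega^2\,x\cdot x+\sum_\alpha\frac{c_\alpha}{(\alpha\cdot x)^2}$.

Here $\alpha$ runs over the unit normals to the mirrors of an irreducible finite real reflection group, and $c_\alpha$ is invariant under the group.

\item[{\bf [E5]}] On a plane, $V=c\,y\,x^{-2/3}$. This is the potential of \cite{PW}.
\end{itemize}

An {\it orthogonal sum} is a sum of blocks on mutually orthogonal subspaces.

\begin{theorem}
Let $n\ge3$. A real algebraic potential on $E_n$ is superintegrable if and only if, up to a Euclidean motion and an additive constant, it has one of the following forms.
\begin{itemize}
\item[I.] An orthogonal sum, spanning $E_n$, of blocks {\bf [E1,E3,E4]} whose frequencies $\omega$ are nonzero and have rational ratios.
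\item[II.] An orthogonal sum of blocks {\bf [E2,E5]} and of blocks {\bf [E3,E4]} with $\omega=0$.
\item[III.] $\gamma/|x|$ plus an orthogonal sum of blocks {\bf [E3,E4]} with $\omega=0$.
\end{itemize}
In each case there are $2n-1$ independent constants polynomial in the momenta.
\end{theorem}

We first check that these potentials are superintegrable. For {\bf [E3]} put $L=\frac12\ell^2=\frac12p_\varphi^2+1/G$, $\lambda=1/L$ and $d\theta=\ell\,dt/r^2$. Then
\begin{equation}
d\varphi=\frac{h\,dG}{\sqrt G},\qquad d\theta=\frac{h\,dG}{\sqrt{G-\lambda}},\qquad
h=-\frac12\sum_j\frac{k_j}{\sqrt{e_j-G}},\label{polar}
\end{equation}
and $r=\delta/\cos(\theta-\theta_0)$ when $\omega=0$.

For {\bf [E5]} we record a more general formula. Put $x=\frac23s^{3/2}$, $V=y/s+bs+cy$ and $dt=s\,d\tau$. The equations of motion give
\begin{equation}
p_y'=-1-cs,\qquad s''''+2bs''+cs+1=0,\qquad {}'=d/d\tau.\label{pw}
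\end{equation}

Each block of type II has a full set of phase space coordinates that are polynomial in the momenta and evolve polynomially in $t$.
\begin{itemize}
\item For {\bf [E2]} use $H$, and $t=-\int x'(H-p^2/2)\,dp$ multiplied by powers of the $H-e_j$.
\item For {\bf [E3]} use $r^2$, $rp_r$, $H$ and the even and odd parts in $\ell$ of the constant
$$(p_r+i\ell/r)^M\prod_j\bigl(p_\varphi\sqrt G+i\ell\sqrt{e_j-G}\bigr)^{Mk_j},$$
with $M>0$ and the signs of the roots chosen so that $Mk_j\in\N$.
\item For {\bf [E4]} the Lax equations \cite{CFS} make the $\alpha\cdot x(t)$ the eigenvalues of a matrix linear in $t$. Use their power sums and the derivatives of these.
\item For {\bf [E5]} use (\ref{pw}) with $b=c=0$, where $\tau=-p_y$.
\end{itemize}
On the algebra they generate, $d/dt$ is a locally nilpotent derivation. Its kernel has transcendence degree $2n-1$, which settles type II.

For {\bf [E3,E4]} these functions generate finite dimensional modules for the algebra $sl_2$ spanned by $H,\ x\cdot p,\ x\cdot x$. When $\omega\ne0$ they therefore give polynomial coordinates that evolve as $e^{im\omega t}$, $m\in\Z$. For {\bf [E1]} use $\prod_j(p\pm i\sqrt{2(V-e_j)})^{Mk_j}$. Products of total frequency zero settle type I.

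For type III let $\frac12\ell^2$ be the angular Hamiltonian and $d\theta=\ell\,dt/r^2$. The homogeneous polynomial constants for $\gamma=0$ have the form $r^{-m}I$, with $I$ a function of $rp_r$ and the angular variables. Setting $rp_r=\pm i\ell$ in $I$ gives angular functions that evolve as $e^{\pm im\theta}$. Also $\ell p_r\pm i(\ell^2/r+\gamma)$ evolves as $e^{\mp i\theta}$. Take products of total frequency zero, and then their even and odd parts in $\ell$.

From now on $V$ is superintegrable and all variables are complex.

\section{Limits and periods}

The first lemma is a form of Ziglin's lemma \cite{ZIG}. A loop may always be replaced by a multiple of itself.

\begin{lemma}\label{lim}
Subject a system with algebraic trajectories to an algebraic change of variables depending on $\eta$, and to a change of time, so that the equations converge as $\eta\to0$. Then the limit has algebraic trajectories. If the equations are regular and single valued along a loop on a generic limit trajectory, then for small $\eta$ the nearby trajectories also close up.
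\end{lemma}
\begin{proof}
By taking symmetric functions we may assume that the first integrals are rational on the cover where the equations are single valued. The order of vanishing at $\eta=0$ restricts to a divisorial valuation on the field generated by $\eta$ and the integrals. Hence there is a complete set of integrals with finite, independent limits. They are coordinates on a transversal, and the return map preserves them.
\end{proof}

Suppose that the terms of $V$ below some order in $\eta$ would by themselves leave these loops closed, and let $U$ be the next term. The leading displacement around the loop is the Hamiltonian vector field of $\oint U\,dt$. This gives the Poincar\'e--Melnikov condition
\begin{equation}
\oint U\,dt\quad\text{is independent of the limit trajectory.}\tag{M}
\end{equation}
The supposition holds if the loop is contractible in a part of the trajectory where the earlier terms are regular.

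A {\it zoom} is a dilation, possibly combined with a complex rotation, with the energy scaled like the leading term of $V$. The limit is the motion in that leading term. If one coordinate of the limit is free, it serves as a clock. The remaining motion then has {\it algebraic time}, meaning that $t$ is an algebraic function on each trajectory.

At high energy the limit trajectories are lines. Take a loop on a non-null line, with arc length $ds$, along which $V$ returns to its branch. The nearby trajectories for $\varepsilon V$ close up, so $X''=-\nabla^\perp V$ has single valued solutions $X$ normal to the line. The action $\oint\sqrt{1-2\varepsilon V}\,ds$ is constant in a family of closed trajectories. Expanding it in $\varepsilon$, we find that
\begin{gather}
\oint V\,ds\quad\text{is independent of the line,}\tag{P1}\\
\oint(X\cdot\nabla V+V^2)\,ds\quad\text{is independent of the line.}\tag{P2}
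\end{gather}
We test these conditions on vanishing cycles, as in the theory of algebraically integrable bodies \cite{VAS}.

Suppose that $V=\Phi+U+U'$ along an arc joining two branch points on the line $x+tp$. Here $\Phi$ is holomorphic, $U$ has only fractional powers at the first end and is holomorphic at the second, and $U'$ behaves in the opposite way. Integrate by parts in (P2), on the commutator of the loops around the two ends. For each pair of exponent classes modulo $\Z$ we get a nonzero multiple of $|p|^3\langle U,U'\rangle$, where
\begin{equation}
\langle U,U'\rangle=\iint_{t<t'}(t'-t)\,\nabla U(x+tp)\cdot\nabla U'(x+t'p)\,dt\,dt'\label{cross}
\end{equation}
is regularized at the ends. Two further integrations by parts show that, for nonzero $a,b>-1$ and $i,j\in\N$,
\begin{equation}
\iint_{\sigma,\sigma'>0,\ \sigma+\sigma'<1}(1-\sigma-\sigma')(1-\sigma)^j(1-\sigma')^i\,d(\sigma^a)\,d(\sigma'^b)>0.\label{pos}
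\end{equation}

\begin{lemma}\label{darboux}
A potential that is homogeneous of degree $s>2$ and has algebraic trajectories vanishes on every non-null invariant line through the origin. This includes lines on which the motion is a limit of trajectories.
\end{lemma}
\begin{proof}
The periods of $dt$ are the derivatives of the actions with respect to the energy $E$. So they are locally constant on a generic energy surface. Take an affine open part of this surface that is fibred by trajectories and has a finite unramified multisection. By the Leray sequence, the class of $dt$ on the fibres extends to a first cohomology class of the open part. We may take this class odd under $p\to-p$.

The energy surface is a bundle of quadrics over the graph of the potential, so the first cohomology of a smooth compactification is even. An odd class is therefore a combination of logarithmic forms. Thus $dt=dA+\sum c_j\,d\log B_j$ on trajectories, with $A$ and $B_j$ algebraic. This form persists in limits, after normalizing $B_j$ and $A$ by constants. But $dr/\sqrt{E-cr^s}$ with $c\ne0$ is a holomorphic differential, and so is not of this form.
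\end{proof}

\section{The singularities of the potential}

Near a generic point of a hypersurface $f=0$, a branch of $V$ has a Puiseux expansion $\sum u_af^a$. The exponents $a\notin\N$ are called {\it singular}. The hypersurface is {\it null} if its normal is null, and {\it curved} if it is not a hyperplane.

\begin{lemma}\label{local}
{\rm(a)} Along a hyperplane, the negative integer powers are $P_m/f^m$ with $m\ge2$ and $P_m$ a polynomial of degree at most $m-2$. At infinity, the terms of degree $s\in\N$ are polynomials, and the term of degree $-1$ is a multiple of $1/|x|$.

{\rm(b)} A non-null singular hypersurface is a hyperplane. Either its exponents are at least $-2/3$, or it is a {\rm mirror}: the branch is $c/f^2$ plus a holomorphic function even under reflection.

{\rm(c)} A curved singular hypersurface is a quadric or the envelope of a curve of hyperplanes. Its singular exponents are half-integers, and the least of them is negative.
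\end{lemma}
\begin{proof}
For (a), apply (P1) to the residue where a line meets the hyperplane. The residue is rational in $p$, so it cannot be $c/|p|$ unless $c=0$. Separating the powers of the normal component of $p$ shows that the derivatives of $u_{-m}$ of order $m-1$ vanish. At infinity the residue is $\sum_s(x\cdot\nabla)^{s+1}V_s(p)/(s+1)!$, and we separate the degrees in $x$.

Let the hypersurface be curved. On lines near a generic tangent line, $f$ behaves like $t^2-\Delta$, and $f^a$ has periods proportional to $\Delta^{a+1/2}$. By (P1) and A1, the least singular exponent lies in $-\frac12-\N$. This holds for all linear combinations of branches, so every singular exponent is a half-integer.

Near a line with contact of order exactly three, $(t^3-\Delta)^a\,dt$ would have nonconstant periods. So all asymptotic tangents have contact of order at least four. Classically, a surface with this property is developable or a quadric. Applying this to generic three-dimensional sections gives (c).

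At a non-null hypersurface with leading exponent $a<0$, a zoom gives the potential $x^a$ with algebraic time. By A2, $a\in\{-2,-\frac23,-\frac25,\dots\}$. So the hypersurface is not curved.

Let $a=-2$, and let $u_bx^b$ be the first term that is not an even power. For an even potential the equations are holomorphic in $x^2$, $xp_x$, $\frac12p_x^2+c/x^2$ and the tangential variables. Hence (M) applies. On the limit trajectories $x^2=2et^2+c/e$, and by A1 some period of $x^b\,dt$ is a nonzero multiple of $e^{-b/2-1}$. So there is no such term.
\end{proof}

A {\it pencil} consists of all hyperplanes through a subspace of codimension two, its {\it axis}, or of all hyperplanes parallel to a given one. Decompose $V=\sum V_\rho$ into isotypic components for its monodromy group. Each $V_\rho$ is a linear combination of branches of $V$.

\begin{lemma}\label{split}
We have
\begin{equation}
V=\frac{\gamma}{|x-v|}+R+\sum_\Pi W_\Pi.\label{dec}
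\end{equation}
Here $v$ is real, and $R$ is a real polynomial $P$ plus polar terms as in Lemma \ref{local}{\rm(a)}. The term $W_\Pi$ is the sum of the nontrivial $V_\rho$ branched only along hyperplanes of the pencil $\Pi$. If $\gamma\neq0$, every other isotypic component $\Phi$ satisfies
\begin{equation}
(x-v)\cdot\nabla\Phi+2\Phi=\mathrm{const}\quad\text{on the cone }|x-v|^2=0.\label{cone}
\end{equation}
\end{lemma}
\begin{proof}
The trivial component is $R$. Let $\rho$ be nontrivial and $V_\rho\neq0$. By (P1), $\nabla V_\rho\,dt$ has no periods. So it has a unique primitive $F(x,p)$ of type $\rho$, which is rational and homogeneous of degree $-1$ in $p$.

Thus $F$ has a pole in $p$, whereas $p\cdot\nabla F$ has none. The polar set is therefore a divisor in the space of lines, and the leading coefficient of $F$ is constant along these lines. So $\rho$ has a vector invariant under the monodromy along a generic such line. By Zariski's theorem, that line is not transversal to the projective branch locus of $\rho$. There are two cases.

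In the first, the lines meet a variety $Z$ of codimension two. The monodromy along generic lines through a point of $Z$ is a normal subgroup, so it acts trivially. Hence the branch locus is a cone over each point of $Z$. It is not a single hyperplane, so $Z$ is linear and $\rho$ belongs to a pencil.

In the second, the lines touch a curved component $\Sigma$. Suppose that $\Sigma$ is the envelope of a curve of hyperplanes, and let $\lambda_1,\dots,\lambda_d$ be those through $x$. The span of the branches of $V_\rho$ is then $\sum M_j$, where $M_j$ consists of its elements single valued on $\lambda_j$. Such elements are rational in $x$, with coefficients algebraic in $\lambda_j$. So $\rho$ is branched only along $\Sigma$ and some of these hyperplanes.

If $\Sigma$ is a quadric $f=0$ of projective rank at least four, the same argument in a generic plane shows that $\rho$ is branched along $\Sigma$ alone. Then $V_\rho$ is $\sqrt f$ times a rational function.

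A null quadric satisfies $\nabla f\cdot\nabla f=\kappa f$. If $\kappa\ne0$, it is a light cone $x_1^2+\dots+x_k^2=0$ with $k\ge3$. If $\kappa=0$, the gradients of $f$ span a totally null space.

{\it Light cones.} In suitable coordinates the cone is $z=0$, and the metric in the first $k$ variables is $2\,dz\,dw+w^2dy^2$. For $|z|\ll|w|\ll1$ let $z^{\alpha-1}w^{\beta-1}$ be the leading monomial of $V$, and suppose $\alpha<0$. Balancing it against the energy gives $\beta>0$ by A4. Balancing it against $p_y^2/2w^2$, and replacing $w$ by $1/w$, gives $\beta<0$. In both limits the other coordinates are frozen.

Hence the leading exponent is $-1/2$. Now (P1) makes $p_1^2+\dots+p_k^2$ proportional to $p\cdot p$ on each tangent hyperplane. So $k=n$, and the leading coefficient is constant. By Lemma \ref{local}(c), whose proof uses only (P1), the part of $V$ branched along the cone is exactly $\gamma/r$ with $r=|x-v|$.

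Put $v=0$. For this term $X=\gamma r\,x_\perp/x_\perp^2$, where $x_\perp$ is the component of $x$ normal to the line. On the vanishing cycle $\oint r\,ds=\frac12x_\perp^2\oint ds/r$. Letting $x_\perp^2\to0$ in (P2) gives (\ref{cone}). A second Coulomb term would violate (\ref{cone}). So $v$ is unique, and hence real.

{\it Other curved hypersurfaces.} Suppose that a non-null line touches $\Sigma$ and $\bar\Sigma$ at distinct generic points with non-orthogonal normals. Suppose also that, along an arc joining these points, $V=\Phi+U+U'$ as in (\ref{cross}), with $U,U'\ne0$. On nearby lines the two ends dominate the integral, and
$$\langle U,U'\rangle\sim C\Delta^{a-1/2}\Delta'^{\,a'-1/2},\qquad C\ne0,\quad a,a'<0.$$
This contradicts (P2). It remains to find such a line.

Let $\Sigma$ be a quadric of rank at least four with $\kappa=0$. Then $f$ depends on a set of null coordinates that take arbitrary complex values at real points. So the points $x_0\in\Sigma$ whose tangent hyperplane contains $\bar x_0$ are Zariski dense. The real line through $x_0$ and $\bar x_0$ will do.

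Let $\Sigma$ be the envelope of a curve $Z$ of null hyperplanes. If all tangent lines of $Z$ met all those of $\bar Z$, both curves would lie in one real plane, and $\Sigma$ would be a light cone. So two generic tangent lines are skew. It follows that a generic line in $\lambda\cap\mu$, for generic $\lambda\in Z$ and $\mu\in\bar Z$, touches $\Sigma$ and $\bar\Sigma$ as required.

Take a generic real point $x$. A monodromy around $\Sigma$ is a transposition of some $\lambda_i,\lambda_j$ along a path in $Z$, and it fixes the other $M_l$. Some such transposition $\tau$ moves $V$. We can assume $\lambda_j\ne\bar\lambda_i$. Indeed, if $Z=\bar Z$ then $d\ge4$, and a transposition of $\lambda_i,\bar\lambda_i$ is a product of transpositions involving a third hyperplane. No $\lambda_i$ is real, so $\bar\tau$ involves a disjoint pair, and it also moves $V$.

Take a generic line through $x$ in $\lambda_i\cap\bar\lambda_i$. Intersecting hyperplanes with this line maps the two paths to arcs from $x$ to the points of tangency. Along their union, $U=(V-\tau V)/2$ and $U'=(V-\bar\tau V)/2$ are as required.
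\end{proof}

Call $\Pi$ {\it essential} if $W_\Pi\ne0$. The set of essential pencils is invariant under conjugation. Continuation along a hyperplane outside $\Pi$ reaches every branch of $W_\Pi$, and these branches sum to zero. By Lemma \ref{local}(a), $W_\Pi$ has no poles along such a hyperplane.

Thus, for a parallel pencil, $W_\Pi$ is a polynomial on each of its hyperplanes. For a pencil with an axis, $W_\Pi$ is a finite sum of terms that are polynomial along the axis and homogeneous of integer degree at most $-2$ across it.

A fractional power along a hyperplane cannot cancel between different pencils. Its coefficient is a polynomial for the parallel pencil, and is branched exactly along the axis for any other.

\section{Pencils with an axis}

Call such a pencil {\it non-degenerate} if its plane of normals is non-degenerate. It then contains exactly two null hyperplanes, $z=0$ and $w=0$, and we use coordinates with
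$$H=p_zp_w+\tfrac12p_y^2+V(z,w,y).$$

\begin{lemma}\label{stair}
The branches obtained from one germ of $V$, by continuation near a generic point of $z=w=0$, cannot have exponents below $-1$ along both $z=0$ and $w=0$.
\end{lemma}
\begin{proof}
Suppose they do. For $\sigma,\tau>0$ define a non-archimedean norm by $|z|=e^{-\sigma}$ and $|w|=e^{-\tau}$, with functions of $y$ having norm one. Use the singular expansion along $z=0$ for $\sigma\ge\tau$, and that along $w=0$ for $\sigma\le\tau$. They agree on the diagonal.

The function $N=\log|zw(V-E)|$ is continuous, homogeneous, piecewise linear, and positive on both axes. Consider a piece $N=-\alpha\sigma-\beta\tau$ on which $N>0$. A zoom and A4 show that $\alpha\beta<0$. So every segment of the curve $N=2$ has positive slope.

Start near the origin and move right until $N=2$, then up until $N=2$ again, then right, and so on. For a generic starting point this staircase avoids the corners of the curve, and it has infinitely many steps.

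Put $m=zp_z$, $m'=wp_w$ and $\Lambda=zw(V-E+\frac12p_y^2)$. The motion is generated by $mm'+\Lambda=0$, with $m,m'$ conjugate to $\log z,\log w$. On horizontal steps extend the norm as a Gauss norm with $|m'|=|p_y|=e$. On vertical steps use $|m|=|p_y|=e$. The two extensions agree where $N=2$.

Inside a horizontal step $|\Lambda|<e^2$. So the vector field divided by $m'$ is $z\partial_z$ plus terms that strictly decrease norms. A rational constant of the motion $F$ therefore has $|z\partial_zF|<|F|$, which means that $|F|$ does not depend on $\sigma$. Vertical steps are similar. Thus $|F|$ is constant along the staircase.

Now $z$ and $w$ satisfy a relation $\sum F_{ij}z^iw^j=0$ whose coefficients are constants of the motion. At every point two of its terms have equal norm. The staircase then lies in finitely many lines, which is false.
\end{proof}

It follows that {\it every exponent below $-1$ along a null hyperplane is an integer}. A fractional one along $z=0$ would come from some $W_\Pi$. Let $w=0$ be the conjugate hyperplane. If it lies in $\Pi$, then $W_\Pi$ has such exponents along both. If not, continue the conjugate singular branch along $w=0$ until $W_\Pi$ is on its singular branch. Either way Lemma \ref{stair} is contradicted.

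\begin{lemma}\label{lead}
At the axis of a non-degenerate essential pencil, the leading term of $V$ is an irrational function $W=1/(r^2G(\varphi))$. It satisfies (\ref{polar}) with rational $k_j$ and distinct $e_j$, one of which may be zero.
\end{lemma}
\begin{proof}
Let $V_s$ be the leading term, homogeneous of degree $s\le-2$ in $z,w$. Suppose $s<-2$. Then $s$ is an integer. By (P1), $V_s\,dt$ has no periods on lines in the plane, so it is not a holomorphic differential. Mirrors contribute only in degree $-2$, so it has a pole on a null line.

Say $V_s\sim z^{-m}w^k$ at $z=0$, where $k\in\N$ by Lemma \ref{local}(a). Then A4 gives $k=0$. Zoom with $z$ of slightly higher order than $w$. The limit trajectories are
$$z=t,\qquad w=w_0+Et+Ct^{\alpha},\qquad\alpha=s+1\le-2.$$
Since $W_\Pi\ne0$, the expansion of $V$ contains monomials $z^iw^j$ with $j\notin\N$. For generic weights there is a unique first one.

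Apply (M) to it, on a figure eight around two adjacent zeros of $w$, or on a circle around one zero if $j\in\Z$. Differentiate once in $w_0$ and $k$ times in $E$, at $E=0$. The substitution $T=-Ct^\alpha/w_0$ gives a nonzero multiple of
$$\frac1{\Gamma(1-A)\Gamma(1-B)\Gamma(A+B)},\qquad A=\frac{i+k+1}\alpha,\quad B=j-k.$$
As $|\alpha|\ge2$, we can take $k$ large with $A+B\notin\Z$. The expression is then nonzero, contrary to (M).

So $s=-2$, and $W$ is $W_\Pi$ plus a rational function. In the zoom $e^{i\theta}$ is algebraic, so the periods of $d\theta$ do not depend on $\lambda$. Apply A2 to $h=\sqrt G\,d\varphi/dG$. The form $d\varphi$ has only simple poles, with residues in $i\Q$. This leaves the stated $h$.
\end{proof}

\begin{lemma}\label{sep}
In the situation of Lemma \ref{lead}, one of the following holds.

{\rm(a)} $V-W$ is invariant under rotations about the axis, and $\Pi$ is real.

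{\rm(b)} After a rotation, $W=C/(r^2\sin^2\kappa\varphi)$ with $0<\kappa\notin\Z$. The first non-invariant term of $V-W$ is branched along $z=0$ and $w=0$. Its degree $s$ satisfies $\kappa\in\pm(s-2\N)$.
\end{lemma}
\begin{proof}
Suppose $V-W$ is invariant. Then its branch hyperplanes outside $\Pi$ have normals orthogonal to the plane of $\Pi$. Since $\alpha\cdot\bar\alpha>0$, no hyperplane of $\bar\Pi$ has such a normal. Hence $\bar\Pi=\Pi$.

Otherwise let $r^su(\varphi)$, $s>-2$, be the first non-invariant term. By (\ref{dec}) the earlier terms of $V-W$ are polynomials in $r^2$. With only these terms $L$ is conserved. The equations for $r^2$, $rp_r$, the planar energy, $y$ and $p_y$ are holomorphic, and the residues of $d\theta$ at $r^2=0$ are exactly $\pm i/2$. So (M) applies. Since $\delta$ can be varied,
\begin{equation}
\oint\cos^{-s-2}(\theta-\theta_0)\,u\,d\theta=0\label{euler}
\end{equation}
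for all $\theta_0$, all $L$ and all loops.

This implies that {\it $u$ is holomorphic in $\theta$ at all points of a fibre $\theta=\theta_*\pmod\pi$ if it is so at one of them}. For integer $s$, the residues in (\ref{euler}) give a differential equation for $u$ with constant coefficients. For other $s$, use a figure eight around two zeros of the cosine, one near each of two points of the fibre. A singular power $(\theta-\theta_*)^c$ at only one of these points gives a period singular in $\theta_0$, because $1/\Gamma(-c)\ne0$.

Suppose $h$ has a zero of order $m$ at a finite $G_0$. Put $G=\lambda+\zeta^2$, with $\lambda$ near $G_0$. Then $\theta=2\int h\,d\zeta$ maps a small disc onto a disc with degree $2m+1$. Its only critical points are the two points $\pm\zeta_0$ over $G_0$. They have multiplicity $m+1$ and distinct critical values.

So each critical fibre also contains an ordinary point, and $u$ is a single valued holomorphic function of $\theta$ on the disc. Hence $u$ takes the value $u(G_0)$ at a point that moves with $\lambda$. Thus $u$ is constant, a contradiction.

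By A3, $h$ has one term, or two with $k_1=\pm k_2$. If some $e_j=0$, then $1/G=Ae^{i\kappa\varphi}+Be^{2i\kappa\varphi}$. All exponents of $W$ along one null line are then below $-1$, hence integers, and $W$ is rational. This is excluded, so
$$\frac1G=\frac{a+b\cos\kappa\varphi}{\sin^2\kappa\varphi},\qquad
\cos\kappa\varphi=A\cos\kappa\theta+B,$$
where $B=-b/2L$ and $A^2=1-a/L+B^2$. Since $W$ is irrational, either $\kappa\notin\Z$, or $\kappa$ is odd and $b\ne0$.

The values of $\cos\kappa\varphi$ on a fibre of $\theta$ have mean $B$. If $\kappa\notin\Z$, they have variance $A^2/2$. So they cannot all stay at singular points of $u$ as $L$ varies. Hence $u$ is a polynomial in $\cos\kappa\varphi$, say of degree $c\geq1$.

By (\ref{euler}) and A1, each frequency of $u$ in $\theta$ lies in $\pm(s-2\N)$. Letting $L\to0$ shows which frequencies occur. If $b\ne0$, then $0$ and $\kappa$ occur, so $\kappa$ is even. If $b=0$ and $c$ is even, then $0$ and $2\kappa$ occur, so $\kappa\in\Z$. Both cases are excluded. Thus $b=0$ and the frequency $\kappa$ occurs, which gives (b).
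\end{proof}

\begin{lemma}\label{real}
All exponents along null hyperplanes exceed $-1$. Every essential pencil with an axis is real.
\end{lemma}
\begin{proof}
Suppose there is a pole along a null hyperplane $z=0$ with normal $\xi$. Let $w=0$ be its conjugate, and $\Pi_0$ the pencil they span. By Lemma \ref{sep}, the polar part comes from $R$, from $W_{\Pi_0}$, and from pencils whose hyperplanes are all parallel to the vector $\xi$.

If $W_{\Pi_0}$ contributes, its polar part changes under continuation around the axis while the others do not. If it does not contribute, continuation along $w=0$, which is transversal to $\xi$, reaches every joint branch of the other pencils. In both cases Lemma \ref{stair} is contradicted.

Let $\Pi$ be essential with a degenerate axis. The terms of $W_\Pi$ of degree below $-2$ give holomorphic differentials without periods, so they vanish. The term of degree $-2$ also vanishes if all normals of $\Pi$ are null.

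Otherwise a zoom gives an irrational potential $f(x/z)/z^2$, with $\nabla z$ null and orthogonal to $\nabla x$. Here $z$ is linear in $t$, and $q=x/z$ moves in the potential $f$ with algebraic time $-1/t$. By the first part, $qf\to0$ whenever $q\to\infty$. Then A2 leaves only $q=q_0+cf^{-1/2}$, so $f$ is rational. This is a contradiction.

It remains to exclude a non-real $\Pi$ in case (b) of Lemma \ref{sep}. Let $z_1,z_2$ define its null hyperplanes, and $z_3=\bar z_1$, $z_4=\bar z_2$ those of $\bar\Pi$. A line meets them at $t_1,\dots,t_4$. Choose characters $\chi,\chi'$ occurring in $W_\Pi,W_{\bar\Pi}$. Take the component of (P2) of type $\chi\chi'$, on the commutator loop around $t_2,t_3$.

A product contributing to this component is branched along all four hyperplanes. Apart from the product of $V_\chi$ and $V_{\chi'}$, it has one factor branched along $z_1=0$ and the other along $z_2=0$, and neither belongs to $\Pi$. Their exponents exceed $-1$, so its period is $o(|t_1-t_2|^{-1})$ as $t_1\to t_2$. The same must then hold for $V_\chi,V_{\chi'}$.

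Now put $z_1=\eta(t-t_1)$ and let $\eta\to0$. If $V_\chi\sim z_1^az_2^{-2-a}$, the leading coefficient of this period is
$$\oint(t-t_1)^{a-1}(t-t_2)^{-2-a}\,\Psi\,dt,\qquad\ddot\Psi=-\nabla z_1\cdot\nabla V_{\chi'}.$$
In polar coordinates for $\bar\Pi$, differentiation shows that $\Psi$ is a nonzero affine function times the $\chi'$-component of $\int d\varphi/G$. This integral is a multiple of $\cot\kappa\varphi$. Its components are multiples of $\zeta^j/(1-\zeta^q)$, with $\zeta=e^{2i\kappa\varphi}$.

So $\Psi$ has at most a simple zero at $t_2$. The displayed period then has a pole at $t_1=t_2$, a contradiction.
\end{proof}

\section{Parallel pencils}

We write $W_\alpha$ for the term of the parallel pencil with normal $\alpha$.

\begin{lemma}\label{null1}
Let $\xi$ be null and $W_\xi\ne0$. Then $W_\xi$ has only one branch hyperplane $z=0$, which spans an essential pencil with its conjugate $w=0$. If $W_\xi$ has total degree $s_0$, then $P$ has a term of degree $2s_0+2>s_0$ that depends on $z,w$.
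\end{lemma}
\begin{proof}
Let $z=0$ and $w=0$ be any branch hyperplanes of $W_\xi$ and $W_{\bar\xi}$. Some sheet of $V$ is branched along both. If their pencil is not essential, then (\ref{cross}) applies near their intersection.

Use short segments along which $|z|\ll|w|$. Then $U\sim z^aw^j$ and $U'\sim z^iw^b$. By (\ref{pos}), $\langle U,U'\rangle$ has a nonzero leading term independent of $p_y$. This contradicts (P2). So the pencil is essential, and therefore real. This proves the first statement. It also shows that $W_\xi$ is a finite sum of monomials $z^aw^jy^k$ with $-1<a\notin\Z$.

Take the part of (P2) branched along exactly $z=0$ and $w=0$, and expand it for lines scaled to infinity. By the computation just made, the top terms of $W_\xi$ and $W_{\bar\xi}$ give a nonconstant period, coming from total degree $2s_0$. Every other product has a factor $W_\Pi$, of degree $-2$. Only a term of $R$ of degree $2s_0+2$ can supply the cancellation.
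\end{proof}

Now let $\alpha\cdot\alpha=1$ and $W_\alpha\ne0$. Use orthonormal coordinates $(x,y)$, with $x$ along $\alpha$. Expand a branch of $V$, for fixed $x$ and large $y$, in terms homogeneous in $y$. Let $D$ be the top degree. Let $V_d$, of degree $d$, be the highest term that depends on $x$.

\begin{lemma}\label{fast}
Suppose $d>\max(0,D-2)$. Then $d=1$ and, after a shift of $x$, the part of $V_d$ depending on $x$ is $u(y)x^{-2/3}$. No other hyperplane $x=\mathrm{const}$ is singular.
\end{lemma}
\begin{proof}
Scale $y$ by $Y\to\infty$ and time by $Y^{-d/2}$. In the limit $y$ moves freely, and $\ddot x=-\partial_xV_d(x,y(t))$. Slowing $y$ down shows that, for fixed $y$, the potential $V_d$ has algebraic time. By A2 it has no critical points.

We claim that $V$ is not singular at any $x_1$ where $V_d$ is regular. If all singular exponents at $x_1$ exceed one, apply (M) to the first singular term, on trajectories nearly tangent to $x=x_1$. By A1 its period is not constant.

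If some singular exponent is less than one, let $x-x_1$ shrink as a power of $Y$, until such a term first balances the linear term of $V_d$. The limit potential is a finite sum of at least two nonconstant powers, and has algebraic time. But such a sum has a critical point. This proves the claim.

Since $W_\alpha\ne0$, the claim shows that $V_d$ is not a polynomial in $x$. So it is irrational, it involves $W_\alpha$, and $d$ is an integer. Put $y=te$ and $f(x)=V_d(x,e)$. At each point of the Riemann surface of $f$, a further scaling and A5 show that the leading nonconstant exponent is $1$ or $-2/3$. The latter requires $d=1$.

Thus $dx/df$, which has the form in A2, has no zero at finite $f$. If it had a polynomial part, it would have no zeros at all, and $f$ would be linear. So on every sheet it has a zero of order $5/2$ at infinity, and a pole of order $5/2$ at each $e_j$. Hence there is only one $e_j$, and $dx/df=c(f-e_1)^{-5/2}$.
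\end{proof}

\begin{lemma}\label{growth}
Every branch of $V$ has degree at most two at infinity.
\end{lemma}
\begin{proof}
Let $s>2$ be the largest degree, and $V_s$ the term of that degree. By Lemma \ref{null1}, null directions do not contribute to it. For each essential non-null $\alpha$, Lemma \ref{fast} gives $d\le\max(1,s-2)$. So $V_s$ contains no power $x^i$ with $0\ne i<2$. The hyperplane $\alpha^\perp$ is therefore invariant for every branch of $V_s$, and the contribution of $W_\alpha$ vanishes on it.

Among the real subspaces that are intersections of such hyperplanes, including the whole space, choose a minimal one $F$ on which some branch of $V_s$ is nonzero. The motion in $F$ is a limit as in Lemma \ref{lim}. By Lemma \ref{darboux}, $\dim F\ge2$.

No $\alpha^\perp$ cuts $F$ in a real hyperplane $x=0$. Otherwise $V_s|_F\sim x^iQ(y)$ there, with $i\ge2$. The limit $|x|\ll|y|$ would give the potential $x^i$ with algebraic time, contrary to A2.

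So only conjugate pairs $\alpha,\bar\alpha$ contribute on $F$, along with $P$. Branches of distinct parallel pencils can be chosen independently. Choose conjugate branches within each pair, so that $V_s|_F$ is real. If every such choice gives zero, then $P$ does not contribute and every branch is purely imaginary.

In either case some nonzero branch is a constant times a real function on a finite branched cover of the unit sphere of $F$. This function vanishes on the branch locus, by minimality. An extremum gives an invariant line that contradicts Lemma \ref{darboux}.
\end{proof}

Lemma \ref{fast} now applies whenever $d>0$. So for non-null $\alpha$ the polynomial $P$ has no terms $xy_j$, and
\begin{equation}
W_\alpha=f(x)\qquad\text{or}\qquad W_\alpha=u(y)\,x^{-2/3}+g(x).\label{forms}
\end{equation}
Here $u$ is affine and nonconstant, and $g$ is a finite sum of powers $x^b$ with $b>-2/3$.

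\begin{lemma}\label{null2}
No null direction is essential. Consequently case {\rm(b)} of Lemma \ref{sep} does not occur.
\end{lemma}
\begin{proof}
In Lemma \ref{null1} we must now have $s_0=-1/2$, and $P$ has a term linear in $w$. A lower power $z^a$ in $W_\xi$ would give a period that nothing can cancel. So $W_\xi=\beta z^{-1/2}$. The pencil of $z,w$ is in case (b) of Lemma \ref{sep}, with $\kappa\in\frac12+2\N$.

Let $K(w,y)$ be the coefficient of $z^0$ in $V$. On a suitable branch, $K$ grows like $w^k$ with $1\le k\le2$. Changing the sign of $W_{\bar\xi}$ if necessary, we may assume that $K$ contains a fractional power $w^e$ with $e\ge-1/2$. Take $e$ maximal.

Let $w\to\infty$, with $z^{-1/2}$ of the order of $w^k$. Then $y$ is frozen, and up to $o(w^{-1/2})$
$$V=z^{-1/2}u(w)+K(w),\qquad u=\beta+bw^{-3/2}.$$
In the variables $2\sqrt z$ and $\int u\,dw$ the equations for this potential are triangular. The trajectories are
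$$2\sqrt z=-\sqrt Q\int u\,Q^{-3/2}dw,\qquad Q=C+\int(E-K)\,dw.$$
So $uQ^{-3/2}dw$ must have no periods. For the limit $K=w^k$, $u=\beta$, the residue at a double root of $Q$ is a nonzero multiple of $(k-1)(2k+1)$. Thus $k=1$, and $Q$ is quadratic in the limit.

Apply (M) to the first terms singular at $w=0$, on a figure eight around the two points over $w=0$. It gives
$$\oint\bigl(c_1w^{e+1}Q^{-5/2}+c_2w^{-3/2}Q^{-3/2}\bigr)dw=0,\qquad c_1\ne0.$$
This is a multiple of the regularized integral from $0$ to a root of $Q$. As the two roots collide the first term dominates and diverges, a contradiction.

Case (b) of Lemma \ref{sep} needs a second essential pencil through $z=0$. By Lemma \ref{real}, none remains.
\end{proof}

\begin{lemma}\label{orth}
The terms $W_\alpha$ depend on mutually orthogonal real lines and planes. In the second case of (\ref{forms}), $g(x)$ plus the part of $P$ depending on $x$ is a combination of $x^{2/3}$, $x^{4/3}$ and $x^2$.
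\end{lemma}
\begin{proof}
Take branch hyperplanes $x=0$, $x'=0$ of two directions with unit normals $\alpha,\beta$, and put $c=\alpha\cdot\beta$. By Lemma \ref{sep}(a) their pencil is not essential, so (\ref{cross}) applies.

On short segments with $|x|\ll|x'|$, the leading term pairs $\partial_xU$ with the restriction of $\alpha\cdot\nabla U'$ to $x=0$. By (\ref{pos}) this restriction must vanish. In view of (\ref{forms}) there are two possibilities. Either $\alpha\cdot\nabla W_\beta=0$ identically, or $c\ne0$ and $W_\beta$ is of the second kind and homogeneous of degree $1/3$ in $x,x'$. The same holds with $\alpha$ and $\beta$ interchanged.

Let $W_\alpha$ be of the second kind, and return to the limit of Lemma \ref{fast}. In the variables $s,\tau$ of (\ref{pw}) the limit equations are regular at $s=0$. By the last paragraph, the first corrections that can be singular there come from $g$ and from $P(x)$.

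A term $x^b$ contributes $\oint s^{1+3b/2}d\tau$ to (M). Near a double zero of $s$ this is nonconstant unless $3b/2\in\Z$, by A1. This proves the second statement.

If $c\ne0$ we now have, up to factors, $U=x^{-2/3}(x'-cx)$ and $U'=x'^{-2/3}(x-cx')$. The vanishing of the restriction gives $c^2=3$. Take the segment from $(x,x')=(0,B)$ to $(A,0)$. Direct substitution gives
$$\langle U,U'\rangle=c\,(AB)^{-2/3}\bigl(\tfrac23I_0+I_1\bigr).$$
Here $I_0=\iint(1-\sigma-\sigma')(\sigma\sigma')^{-2/3}d\sigma\,d\sigma'>0$, and $I_1>0$ is (\ref{pos}) with $i=j=1$. This contradicts (P2).

So $c=0$, and each term is independent of the other's normal direction. What is left of $\langle U,U'\rangle$ is a nonzero multiple of $\nabla u\cdot\nabla u'$, which must vanish. Since $\alpha\cdot\bar\alpha>0$, every essential direction is real. The function $u$ is then real up to a factor, because $V$ is real.
\end{proof}

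\section{Completeness of the list}

We first split $V$ into blocks. By Lemmas \ref{sep}(a) and \ref{growth}, each essential pencil with an axis gives a block {\bf [E3]}. No $e_j$ is zero, by Lemma \ref{real}. The other terms of $V$, apart from the Coulomb term, do not depend on its plane. If $\gamma\neq0$, the point $v$ lies on its axis.

The poles of $R$ are mirrors. Consider those that belong to no essential pencil. Each is a mirror on every sheet, so every term of (\ref{dec}) is even about it. Its normal is therefore orthogonal to the lines and planes found so far. Its reflection preserves $P$ and permutes these mirrors together with their coefficients.

The normals span a real subspace, on which the reflections generate a finite group invariant under conjugation. Its fixed point there is unique, and hence real. For $g$ in the group, $\bar g^{-1}g$ is positive Hermitian and of finite order, so $g$ is real. On each irreducible component, an invariant polynomial of degree two is a multiple of $x\cdot x$ plus a constant. We obtain blocks {\bf [E4]}.

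Suppose $\gamma\ne0$. Equation (\ref{cone}) excludes both forms in (\ref{forms}). It forces the mirrors to pass through $v$, and gives $P=c_0+c_1|x-v|^2$. For $c_1=0$ we have type III. The term $c_1|x-v|^2$ would add a nonzero multiple of $c_1x_\perp^2$ to (P2) on the vanishing cycle. Hence $c_1=0$.

From now on $\gamma=0$. Each $W_\alpha=f(x)$, with the mirrors parallel to it and the part of $P$ in $x$, is a one-dimensional block. The remaining summand consists of the terms of the second kind in (\ref{forms}) and a real polynomial of degree at most two. If there are no such terms, we diagonalize the polynomial.

Suppose there are such terms, and that the quadratic part of this summand is nonzero. A zoom at infinity shows that the quadratic part has algebraic trajectories, so it is non-degenerate. By letting the other variables $x$ be very large, we may keep a single term $u(y)x^{-2/3}+g(x)$. Normalize the frequency of $x$ to one.

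On large trajectories $x=A\cos t$, (M) and A1 remove $x^{4/3}$ and $x^{2/3}$. They also show that each frequency $\nu$ of the oscillating part of $u(y(t))$ equals $\frac43+2k$ with $k\in\N$. For large $u$ proportional to $e^{i\nu t}$, the substitution $x=e^{-it}q$, $\tau=e^{2it}$ gives $q''=C\tau^kq^{-5/3}$. So $k\le1$ by A5.

Now take $y$ at rest and let $A\to\infty$. The action on a figure eight around two adjacent zeros of $x$ contains a term in $A^{-4/3}$. Up to a nonzero factor, its coefficient is a positive combination of the integrals
$$J_\nu=\int_{-\pi/2}^{\pi/2}Y_\nu\cos^{-2/3}t\,dt,\qquad\ddot Y_\nu+\nu^2Y_\nu=\cos^{-2/3}t,$$
where
$$Y_{4/3}=\tfrac94\cos^{4/3}t,\qquad Y_{10/3}=\tfrac94\cos^{4/3}t-\tfrac{27}{10}\cos^{10/3}t.$$
We have $J_{4/3}=4J_{10/3}>0$, so the action is not constant. This is impossible.

The quadratic part therefore vanishes, and the summand splits into planes and lines. A zoom at infinity and A2 remove $x^{4/3}$. After scaling, each planar block is the potential of (\ref{pw}).

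It remains to match the blocks. A single block is {\bf [E4]}, since $n\ge3$. For two blocks with trajectories $C_1,C_2$, the joint trajectories are the algebraic curves $t_1-t_2=\mathrm{const}$ in $C_1\times C_2$. So the periods of $dt_1$ and $dt_2$ span the same space over $\Q$. The two energies are independent, so these periods are constant. Thus A2 applies to the one-dimensional blocks.

In every block we now have $t_j=A_j+\sum_lc_l\log B_{jl}$. Here the $c_l$ are independent over $\Q$, the $A_j$ are algebraic, and the $B_{jl}$ are algebraic and nonconstant. On the joint trajectories, $A_1-A_2$ and each $B_{1l}/B_{2l}$ are constant.

These curves fill $C_1\times C_2$, so the ratios of $dA_1$ and the $d\log B_{1l}$ are constant. There are therefore two possibilities. Either $t$ is algebraic in every block, or $e^{i\omega t}$ is algebraic in every block for one common $\omega\ne0$.

In (\ref{pw}) with $c\ne0$, $s$ contains exponentials of $\tau$, and $t+\tau/c$ is algebraic and nonconstant. This fits neither possibility. If $c=0$, then $\tau=-p_y$ is algebraic, which forces $b=0$ and gives {\bf [E5]}. By A2, the one-dimensional blocks are {\bf [E2]} in the first case and {\bf [E1]} in the second. These are types II and I, and the theorem is proved.

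\section{Conclusions}

The theorem determines the real algebraic superintegrable potentials in every dimension $n\ge3$. It also shows that algebraic constants of the motion can always be replaced by constants polynomial in the momenta. Table \ref{three} gives the list for ordinary space, which extends that of \cite{EVA} to all orders.

Every block separates in Cartesian or polar coordinates, except for {\bf [E5]} and the Calogero--Moser blocks of rank at least three. Within the algebraic class, the suggestion of \cite{HLN} about angular deformations of the isotropic oscillator and the Coulomb problem is correct once the planar blocks {\bf [E3]} are admitted.

The proof uses the reality of $V$ repeatedly, through $\xi\cdot\bar\xi>0$. It does not classify complex potentials or quantum systems.

\begin{table}[h]
\centering
\begin{tabular}{r||c|c|c|}
 & three lines & plane and line & irreducible\\
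\hline\hline
I & {\bf E1+E1+E1} & {\bf E3+E1} & $A_3,B_3,H_3$\\
\hline
II & {\bf E2+E2+E2} & {\bf E3+E2}, {\bf E5+E2} & $A_3,B_3,H_3$\\
\hline
III & $\sum c_j/x_j^2$ & {\bf E3}$\,+\,c/x_3^2$ & $A_3,B_3,H_3$\\
\hline
\end{tabular}
\caption{The superintegrable potentials in $E_3$. The last column gives the groups for {\bf [E4]}. In row III the term $\gamma/|x|$ is added, and the first entry is the system of \cite{VE}.}
\label{three}
\end{table}

\appendix
\section{Periods in one variable}

All exponents below are rational.

\begin{itemize}
\item[{\bf A1.}] {\it Suppose that neither $\alpha$ nor $\beta$ is a positive integer, and that $t^{\alpha-1}(1-t)^{\beta-1}dt$ has no periods on its Riemann surface. Then $\alpha,\beta\notin\Z$ and $\alpha+\beta\in-\N$.}

If $\alpha$ or $\beta$ lies in $-\N$, there is a nonzero residue. Otherwise the Pochhammer period is a nonzero multiple of $1/\Gamma(\alpha+\beta)$.

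\item[{\bf A2.}] {\it Let $h$ be algebraic, and let the periods of $h(G)\,dG/\sqrt{G-\lambda}$ be independent of $\lambda$. Then $h$ is a polynomial plus a finite combination of powers $(G-e_j)^{-1/2-k}$, $k\in\N$.}

Use loops around $\lambda$ and a nearby singular point $e$. A term $(G-e)^b$ contributes a multiple of $(\lambda-e)^{b+1/2}$. By A1 every singular exponent lies in $-\frac12-\N$. So differences of branches are combinations of the stated powers. The mean of the branches has no finite poles.

Thus a potential on a line whose periods are independent of the energy satisfies
$$x=P(V)+\sum c_{jk}(V-e_j)^{1/2-k},\qquad k\in\N.$$
The terms with $k=0$ contribute logarithms to $t$, and the other nonconstant terms contribute algebraic functions. A nonconstant potential with algebraic time therefore has no critical points. For $V=x^a$, algebraic time requires $a=1/m$ or $a=-2/(2m-1)$, with $m$ a positive integer.

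\item[{\bf A3.}] {\it If $\sum_{j=1}^rk_j(e_j-G)^{-1/2}$, with distinct $e_j$ and $k_j\ne0$, has no finite zero on any branch, then $r=1$, or $r=2$ and $k_1=\pm k_2$.}

On its Riemann surface the function has $r2^{r-1}$ simple poles, and there are $2^{r-1}$ points at infinity. At each of these it vanishes to order $1+2m$, where $m$ is the number of initial moments $\sum\pm k_je_j^l$ that vanish. So $\sum m=(r-1)2^{r-2}$.

For $r\ge2$, at most half of the points have $m>0$. By the Vandermonde determinant $m\le r-1$, with equality at no more than one point. Hence $r=2$ and $k_1=\pm k_2$.

\item[{\bf A4.}] {\it Let the system $p_zp_w+z^{\alpha-1}w^{\beta-1}+1=0$ have algebraic trajectories, with $\alpha<0$. Then $\beta>0$. If also $\alpha+\beta<0$, then $1/\beta\in\Z$.}

After scaling, the monomial is a small perturbation. On the lines $z=ct$, $w=(t+\delta)/c$ its periods are proportional to $c^{\alpha-\beta}$, so by (M) they vanish. The variables $z^\alpha,w^\beta$ interchange the two terms, and give the same conclusion for $1/\alpha,1/\beta$.

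If $\beta\le0$, then A1 shows that $\alpha+\beta$ and $1/\alpha+1/\beta$ are integers, while $\alpha$ and $1/\alpha$ are not. The product of the two sums shows that $\alpha/\beta+\beta/\alpha\in\Z$, so $\alpha=\beta$. Then $2\alpha$ and $2/\alpha$ are both odd, which is impossible.

If $\beta>0$ and $\alpha+\beta<0$, then $1/\alpha+1/\beta>0$, and A1 gives $1/\beta\in\Z$.

\item[{\bf A5.}] {\it Let $d$ be a positive integer and $a\ne0,1$. If all solutions of $\ddot x=t^dx^{a-1}$ are algebraic, then $d=1$ and $a=-2/3$.}

Freezing $t$ and using A2 gives $a=1/m$ or $a=-2/(2m-1)$. For $a=-2$, the residue of $t^dx^{-2}dt$ on free trajectories violates (M).

Otherwise there is a solution $x=Ct^\nu$ with $\nu=(d+2)/(2-a)>1$. Its variations $t^\mu$ must be algebraic, and they satisfy
$$(\mu-\tfrac12)^2=\tfrac14-(1-a)\nu(\nu-1).$$
The right side is negative except when $d=1$ and $a=-2/3$.
\end{itemize}

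\end{document}
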